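\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\sx}{\mathsf x}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}

\title{$K$-cohomology of trigonal curves and the Bass--Tate conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

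\begin{abstract}
Let $C$ be a curve over a number field $k$ which geometrically admits a map of degree at most three to the line.

We show that the Milnor groups $K_n^M(k(C))$ are torsion for $n\ge3$, as Bass and Tate predicted. This covers every curve of genus at most four, and trigonal and hyperelliptic curves of any genus. For these curves the Picard categories of $\cK_n^M$-torsors, $n\geq 3$, are therefore trivial up to torsion.

The proof combines the distribution of smooth values of polynomials with a partition of unity on the Berkovich line.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective geometrically connected curve over a field $k$. Aldrovandi and Ramachandran \cite{AR} obtain Deligne's pairing from a cup product with values in $\cK_2$-gerbes, followed by integration along the curve. What such a categorification adds to intersection theory are the automorphisms of its objects. For torsors and gerbes under the Milnor sheaf $\cK^M_n$, the top automorphism group is
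\[
 \mathrm H^0(C,\cK_n^M)\subset K_n^M(k(C)).
\]
When $k$ is a number field, these groups should be torsion as soon as $n\ge3$. This is a case of the conjecture of Bass and Tate \cite[p.~390]{BT}, according to which the Milnor $K$-theory of a finitely generated field is torsion above its Kronecker dimension. Our main result is the following.

\begin{theorem}\label{main}
Let $k$ be a number field, and suppose that $C_{\Qb}$ has a nonconstant map of degree at most three to $\PP^1$. Then $K_n^M(k(C))$ is torsion for all $n\ge3$. In particular this holds for every curve of genus at most four.
\end{theorem}

Correspondences carry the result to many other curves.

\begin{corollary}\label{cor}
Let $C$ be a curve over a number field. Suppose that every simple factor of its geometric Jacobian either has dimension at most three, or is a factor of a trigonal or hyperelliptic Jacobian. Then $K_n^M(k(C))$ and all the groups $\mathrm H^i(C,\cK^M_n)$ are torsion for $n\ge3$.
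\end{corollary}

Put $F=\Qb(C)$ and write $K_n$ for $K_n^M\otimes\QQ$. Under the hypothesis of Theorem~\ref{main}, $K_3(F)$ is spanned by the products $\lambda\cdot\beta$ with $\lambda\in\Qb^*$ and $\beta\in K_2(F)$ (see \S\ref{reduction}). Theorem~\ref{main} then results from two statements, both made under that hypothesis.

\begin{theorem}\label{units}
If $\varepsilon$ is an algebraic unit, then $\varepsilon\cdot K_2(F)=0$.
\end{theorem}

For the proof we choose generators $y$ of $F^*$ that satisfy an equation $p(x)=q(y)=t$ with separated variables. A symbol $\{x-a,z(t),y-c\}$ can then be evaluated in either of the rational fields $\Qb(x)$ and $\Qb(y)$. When the values of the polynomial $z$ have only small prime factors, comparing the two answers gives many more relations than unknowns. A second moment estimate determines all the solutions of these relations.

\begin{theorem}\label{finite}
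If $\pi$ is an integer of a number field which is divisible by exactly one prime of that field, then $\pi\cdot K_2(F)=0$.
\end{theorem}

Here we write the constant $\pi$ as a product of rational functions, each supported on a small part of the Berkovich line. Theorem~\ref{units} and the vanishing of $K_2$ for the residue curves then give $6\pi\cdot\beta=0$.

The conjecture holds for global fields \cite{BT,Garland}, and hence, by Milnor's exact sequence \cite{Milnor}, for curves of genus zero over them. In positive characteristic it is tied to the conjectures of Tate and Beilinson \cite{Geisser}, and Frobenius weight arguments going back to Soul\'e \cite{Soule} treat varieties of abelian type; see \cite{Kahn}. We know of no published case of a curve of positive genus over a number field. The use of smooth numbers to produce relations is borrowed from index calculus, as applied to $K_2$ of number fields in \cite{BG}. Our estimate is in the spirit of the Tur\'an--Kubilius inequality \cite{Elliott}.

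We do not prove the conjecture for all curves. The identity \eqref{cubic}, on which both halves of the argument depend, is special to degree at most three.

\subsection*{Organization}
Section~\ref{symbols} describes generators for $K_2(F)$ and $K_3(F)$. Section~\ref{smooth} contains the analytic estimate and involves no $K$-theory. We prove Theorem~\ref{units} in section~\ref{sec-units} and Theorem~\ref{finite} in section~\ref{sec-finite}. The main theorem and its corollary are deduced in section~\ref{end}.

\subsection*{Notations}
All symbols are taken with rational coefficients, so they are alternating, roots of unity can be ignored, and $K_n$ is injective in algebraic extensions. We use throughout that $K_2$ vanishes for algebraic extensions of global fields \cite{BT,Garland}. By \cite{Milnor} it follows that $K_3(\Qb(x))=0$, and that every $\beta\in K_2(\Qb(x))$ equals $\sum_a\{\partial_a\beta,x-a\}$, where $\partial_a$ is the tame symbol at $a\in\Qb$. Absolute values of number fields are normalized to satisfy the product formula.

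\section{Symbols on a trigonal curve}\label{symbols}

Let $L=\Qb(x)$ and $[F:L]\in\{2,3\}$.

\subsection{Reduction to constants}\label{reduction}
Let $g,h\in F\setminus L$. In the cubic case $1,g,h,gh$ are dependent over $L$, so
\[
 h=\frac{\alpha+\beta g}{\gamma+\delta g},
\]
where $\alpha,\beta,\gamma,\delta\in L$ are, up to sign, the determinants of three of these four elements. If none of them is zero, the Steinberg relation gives
\begin{equation}\label{cubic}
 \{g,h\}=\Bigl\{g,\frac\alpha\gamma\Bigr\}
 +\Bigl\{\frac\alpha\beta,1+\frac\beta\alpha g\Bigr\}
 -\Bigl\{\frac\gamma\delta,1+\frac\delta\gamma g\Bigr\}.
\end{equation}
In the quadratic case we write $h=(\alpha+\beta g)/\gamma$ and omit $\delta$ and the last term, here and below. The formula only simplifies if a coefficient vanishes. Thus $K_2(F)=L^*\cdot F^*$, a classical fact; see \cite{BT,Becher}. Applying it twice, we find
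\begin{equation}\label{constants}
 K_3(F)=K_2(L)\cdot F^*=\Qb^*\cdot K_2(F).
\end{equation}

\subsection{Separated variables}
Put $q(y)=y^3/(y+1)$ in the cubic case and $q(y)=(y+1)^2$ in the quadratic case. A symbol $\{f,y\}$ is \emph{admissible} if:
\begin{itemize}
\item $q(y)=p(x)$ for a nonconstant rational function $p$;
\item $f\in L^*$ has divisor $[a]-[a']$, and $p$ is unramified at $a$ and $a'$;
\item the values $p(a),p(a'),q(0),q(\infty)$ are distinct.
\end{itemize}

\begin{lemma}\label{moving}
$K_2(F)$ is spanned by $\Qb^*\cdot F^*$ and the admissible symbols.
\end{lemma}

\begin{proof}
Call the span $M$; it contains $K_2(L)$. We first show that $\{f,g\}\in M$ if the divisor of $f\in L^*$ avoids the branch points, and $g$ is invertible over that divisor up to a factor in $L^*$.

We may assume that the divisor is $[a]-[a']$. Writing $g$ as a product, we may also assume that its first order jets over $a$ and $a'$ are general. In the cubic case let $P$ be the minimal polynomial of $g$. Then $g$ is the quotient of $g/P'(g)$ by $1/P'(g)$, and both have trace zero. If $\eta^3+e_2\eta-e_3=0$, then $y=-\eta e_2/e_3$ satisfies $q(y)=-e_2^3/e_3^2\in L$. For each of our two elements, this is a nonconstant rational function of the three conjugates of $g$. So the generality of the jets makes $\{f,y\}$ admissible. In the quadratic case use $y=-2g/\mathrm{Tr}(g)$.

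Next let $g,h$ have disjoint divisors on $C$. By Riemann--Roch, each is a product of functions whose divisors have multiplicities $\pm1$ and at most one point in each fiber of $x$, the additional points being general. Each such function is a quotient of two general sections of $x^*\cO(N)$ with prescribed zeros. We may therefore take for $g$ and $h$ general sections vanishing on two disjoint reduced divisors, each with at most one point per fiber.

At the finitely many fibers that are ramified or contain a prescribed zero, $g$ generates the fiber algebra. There $h$ is a M\"obius transform of $g$ which is general, except that it may have to vanish at one nonzero value of $g$. Hence $\alpha\beta\gamma\delta\ne0$ at these fibers.

At the other fibers, let $g_i,h_i$ be the values on the sheets. The functions $g$, $\alpha+\beta g$ and $\gamma+\delta g$ are invertible off the hyperplanes $g_i=0$, $h_i=0$, $g_i=g_j$, $h_i=h_j$; in the quadratic case only the first two kinds occur. None of the determinants vanishes identically on one of these hyperplanes. By Bertini's theorem, general sections avoid the resulting loci of codimension two. So every term of \eqref{cubic} lies in $M$, by the first part of the proof.

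Finally, a bilinear map on $F^*\times F^*$ which kills pairs with disjoint divisors has the form $\sum_P\ord_P(g)\ord_P(h)\kappa_P$. It is therefore symmetric. The symbol modulo $M$ is also alternating, so it is zero.
\end{proof}

\section{Smooth values of polynomials}\label{smooth}

\subsection{The data}\label{data}
Let $k$ be a totally imaginary field of degree $d$, with ring of integers $\cO$ and infinite places $\sigma$. Let $p=p_1/p_0$ and $q=q_1/q_0$ be rational functions over $k$ in lowest terms. We assume that $p_1$ and $q_1$ are monic, with $n=\deg p_1>\deg p_0$ and $\deg q_1>\deg q_0$.

Let $S$ be the set of places over finitely many rational primes, chosen so that $\cO_S$ is principal and $p,q$ have good reduction outside $S$. Fix $b\in\cO_S$ and finite sets $\Omega,\Omega'\subset\cO_S$ such that $p(\Omega)$, $q(\Omega')$, $\{b\}$ and $\{\infty\}$ are disjoint.

We describe the objects attached to $p$. Those attached to $q$ are defined in the same way and carry a prime.

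Let $M$ be an integer composed of the primes in $S$ and sufficiently divisible by them, and let $m$ be a large even integer. We let $Q\to\infty$ and put $\cL=\log Q$. Implied constants may depend on everything except $Q$.

\subsubsection{Clusters}
Let $\varpi\equiv1\pmod M$ be a prime element whose conjugates have size $\asymp Q^{20/d}$; it will be chosen in Lemma~\ref{sparse}. The \emph{cluster} with \emph{center} $\alpha\in\Omega$ is
\[
 \cA_\alpha=\{\alpha+M\nu/\varpi:\ \nu\in\cO,\ |\sigma\nu|\le Q^{20/d}/\cL\text{ for all }\sigma\}.
\]
Let $\cA$ be the union of these clusters, and let $\cC$ be the analogous set for $\Omega'$. Put $\varpi_a=1$ if $a$ is a center, and $\varpi_a=\varpi$ otherwise. Then
\[
 \mathbf t(a)=\varpi_a^n\,(p_0(a),p_1(a))
\]
is a primitive vector of $\cO_S^2$. For two points $a,a'$ of $\cA\sqcup\cC$, let $\Delta(a,a')$ be the determinant of their vectors, multiplied by a fixed power of $M$ to make it integral. We write $t(a)$ for the value of $p$ or $q$ at the point.

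\subsubsection{The random polynomial}
A \emph{shape} is a family $\mathbf z=(z_\sigma)$ of monic complex cubics that do not vanish on $p(\Omega)\cup q(\Omega')$. Put $H=Q^{3m/2d}$. Given a shape, we choose $z$ uniformly among the cubics in $(t-b)^3+M\cO[t]$ such that:
\begin{itemize}
\item the coefficients of $\sigma z/H-z_\sigma$ have modulus at most $1/\cL$;
\item modulo each prime outside $S$ of norm at most $\log\cL$, $z$ is a prescribed irreducible cubic.
\end{itemize}
We write $\mathbf E$ and $\mathbf P$ for expectation and probability over $z$. Put $Z=p_0^3z(p)$. Then $z[a]=\varpi_a^{3n}Z(a)$ is the value of the cubic form $z$ at $\mathbf t(a)$. Its valuations in $S$ depend only on the cluster.

Let $U\subset\RR^\Omega$ be spanned by $1$ and the functions $\log|\alpha-r|_u$, where $p(r)=b$ and $u$ is a place of $\Qb$ over $S$. Let $V$ be spanned by $U$ and the functions
\[
 X_{\sigma,r}(\alpha)=\log|\sigma\alpha-r|^2,\qquad z_\sigma(p(r))=0.
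\]
We only use shapes for which these $3nd/2$ functions are linearly independent modulo $U$, and likewise for $q$. We regard $U$ and $V$ as spaces of functions on $\cA$ that are constant on clusters. Let $P$ be the orthogonal projection of $\RR^\cA$ with kernel $V$.

\subsubsection{Labels}
For a prime ideal $\pi$ put $\xi_\pi=\log N\pi/\cL$ and $\mu(\pi)=\xi_\pi/N\pi$. The image of $\mu$ under $\xi$ tends to Lebesgue measure. The \emph{labels} for $p$ are the primes with $\xi_\pi\in I=(1,2]$. For $q$ we use $I'=(2,4]$ and replace $m$ by $m'=m/2$. Define
\[
 W_j(\lambda)=\cL\sum\xi_{\pi_1}\cdots\xi_{\pi_j}\ll\cL,
\]
where the sum is over the ordered factorizations of $\lambda\cO_S$ into $j$ distinct labels. Let $\rho_j$ be the $j$-fold convolution of $1_I$.

The number $\log N(z[a]\cO_S)/\cL$ tends to a limit $\Sigma_a$. It equals $3m/2$ at the centers and $3m/2+60n$ elsewhere. The \emph{model law} at $a$ is the uniform law of $(\xi_1,\dots,\xi_m)$ on $I^m\cap\{\sum\xi_j=\Sigma_a\}$. For large $m$, its one- and two-dimensional marginals have continuous positive densities.

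The mean square of $\sum_j\theta(\xi_j)$ under this law is $\langle G\theta,\theta\rangle$, where $G$ is $m$ times the identity plus an integral operator with continuous kernel. If $\sum_j\theta(\xi_j)=0$ almost surely, then $\theta$ is affine, by Cauchy's functional equation. Since the integral operator is compact,
\begin{equation}\label{gap}
 \langle G\theta,\theta\rangle\gg\|\theta\|^2\qquad\text{for }\theta\perp1,\xi.
\end{equation}
Approximating the kernel by step functions shows that \eqref{gap} also holds on any measure space on which the distribution of $\xi$ is close enough to Lebesgue measure.

\subsection{Equidistribution}
We use Mitsui's theorem in the form given in \cite{Kai}. It counts the prime elements of a fixed ideal in a convex subset of a ball of radius $X$, and in a reduced class modulo $\ff$, where $N\ff\le(\log X)^{O(1)}$. With logarithmic weights, the count is a constant times the volume divided by $\varphi(\ff)$, with error $O(X^de^{-c\sqrt{\log X}})$.

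Choose generators for the labels whose conjugates are comparable and whose valuations in $S$ are bounded. Consider the quotients of the numbers $z[a]$ by products of at most two such generators, when these divide $z[a]$. They lie in a fixed fractional ideal, their conjugates are comparable, and their norms lie in $[Q^m,Q^{2m}]$.

Let $\fm$ be the product of a fixed high power of $M$ and the primes of norm at most $\log\cL$. We cover these quotients by $\cL^{O(1)}$ \emph{pieces}. A piece is the intersection of a class modulo $\fm$ with a cube of relative side $\cL^{-4A}$. Here $A\geq10$ is a constant fixed in Lemma~\ref{sparse}.

Fix all the labels but one and apply Mitsui's theorem to the last. This gives the following, for $m-2\le j\le m$ and $N\ff\le\cL^{O(1)}$. On a piece, the mean of $W_j$ over a class modulo $\fm\ff$ is, up to any power of $\cL^{-1}$,
\begin{equation}\label{SW}
 \overline W_j\cdot\frac{N\ff_0}{\varphi(\ff_0)}\cdot1_{\text{class prime to }\ff_0},
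 \qquad \overline W_j=(1+o(1))\,\mathfrak c\,\rho_j(\log N\lambda/\cL).
\end{equation}
Here $\ff_0$ is the part of $\ff$ prime to $\fm$, $\overline W_j$ is the mean over the piece, $\lambda$ is any element of the piece, and $\mathfrak c\asymp\log\log\cL$ does not depend on the piece. Put
\[
 w(a)=\frac{W_m(z[a])}{\mathfrak c\,\rho_m(\Sigma_a)}\ll\cL.
\]

Large moduli can only be controlled on average. We consider ideals with $N\ff\le Q^{C}$, where $Q^C$ bounds the norm of a product of three $\Delta$'s; the constant $C$ is independent of $m$. Let $E(\ff)$ be the sum of the squared moduli of the normalized Fourier coefficients of conductor $\ff$, taken over all the $W_j$ and $W'_j$ and all pieces. For large $m$ the cubes are much longer than the inverse spacing of these frequencies. The large sieve inequality therefore gives
\begin{equation}\label{bessel}
 \sum_\ff E(\ff)\le\cL^{O(1)}.
\end{equation}

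A prime of norm greater than $Q$ is \emph{exceptional} if the $\ff$ divisible by it have total mass $\sum E(\ff)>\cL^{-50}$. By \eqref{bessel} there are $\cL^{O(1)}$ such primes. A point $a$ is \emph{smooth} if $w(a)>0$ and no exceptional label divides $z[a]$. A pair of points is \emph{good} if
\begin{enumerate}[label=(\roman*)]
\item $|\sigma t(a)-\sigma t(a')|\ge\cL^{-A}$ for all $\sigma$;
\item $\Delta=\Delta(a,a')$ has at most $\cL^B$ divisors;
\item $\sum E(\ff)\le\cL^{-20}$, where the sum is over the $\ff$ with at most $\cL^{3B}$ divisors and $N\gcd(\ff,\Delta)>\cL^{B'}$.
\end{enumerate}
For large $Q$, two centers with different values of $t$ form a good pair.

\begin{lemma}\label{sparse}
One can choose $A,B,B'$ and $\varpi$ with the following property. Fix a point $a'$, a cluster, and a residue class modulo a product of at most two non-exceptional labels. Then $(a,a')$ is good for all but a proportion $\cL^{-20}$ of the points $a$ in that cluster and class.
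\end{lemma}

\begin{proof}
Condition (i) fails rarely enough once $A$ is large in terms of $p$ and $q$. Choose $\varpi$ non-exceptional.

Away from the center, $\Delta(a,a')$ is a polynomial in $\nu$ of degree at most a constant $D$. By good reduction, the part of its content prime to $\varpi$ is bounded. A polynomial of degree $D$ which is nonzero modulo $\mathfrak p$ vanishes modulo $\mathfrak p^j$ on a proportion at most $D\min(N\mathfrak p^{-1},N\mathfrak p^{-j/D})$ of the classes.

Let $\fd$ be prime to $\varpi$ and to the given labels. If $N\fd>Q$, then $\fd$ has a divisor with norm in $[Q,Q^2]$ or a prime factor of norm greater than $Q$. In every case, therefore, $\fd$ divides $\Delta$ with frequency $O(\min(N\fd,Q)^{-\delta})$ for some $\delta>0$.

The divisor function satisfies $\tau(\Delta)\ll\sum_{\fd\mid\Delta,\,N\fd\le Q}\tau(\fd)^{O(1)}$; the proof in \cite{Landreau} applies to ideals. With the local densities above, this bounds the mean of $\tau(\Delta)$ by $\cL^{O(1)}$. So (ii) fails rarely enough for large $B$.

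Finally, the mean of the sum in (iii) is at most
\[
 3\cL^{-50}+O\Bigl(\cL^{3B-\delta B'}\sum_\ff E(\ff)\Bigr).
\]
Take $B'$ large, and apply \eqref{bessel} and Markov's inequality.
\end{proof}

\begin{lemma}\label{corr}
Let $a_i$ be at most four points, pairwise good. For each $i$ let $\fd_i$ be a product of $j_i\le2$ distinct labels. Assume that a label dividing both $\fd_i$ and $\Delta(a_i,a_l)$ also divides $\fd_l$. Conditionally on $\fd_i\mid z[a_i]$ for all $i$,
\[
 \mathbf E\prod_i\frac{W_{m-j_i}(z[a_i]/\fd_i)}{\mathfrak c\,\rho_{m-j_i}(\Sigma_{a_i}-\log N\fd_i/\cL)}=1+o(1),
\]
uniformly in these data. At points of $\cC$ the primed quantities are used. The same holds if some of the factors are omitted.
\end{lemma}

\begin{proof}
Fix $i$ and put $\ff=\prod_{l\ne i}\Delta(a_i,a_l)$. We add to $z$ cubic forms that vanish at the other points. In this way we can translate $z[a_i]/\fd_i$ by any element of $\fm\ff$ of relative size $\cL^{-4A}$, while keeping the other values and all the congruences. By (i), the relative change in $z$ is $O(\cL^{-A})$. Up to a negligible boundary effect, we may therefore replace the $i$-th weight by its mean over a class modulo $\fm\ff$ in a piece.

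This mean differs from \eqref{SW} by $O(\cL^{-10})$ in $L^2$. Indeed, the conductors of norm at most $\cL^{3B'}$ are covered by \eqref{SW}. A larger divisor of $\ff$ has a common factor of norm greater than $\cL^{B'}$ with one of the $\Delta(a_i,a_l)$. The corresponding coefficients of $W$ are then bounded by (iii), and those of \eqref{SW} by (ii). The product of the other weights is $O(\cL^3)$, so we may replace each weight in turn by \eqref{SW}.

By (ii), $\ff_0$ has $O(\log\cL)$ prime factors, all of norm greater than $\log\cL$. Hence $\sum_{\mathfrak p\mid\ff_0}1/N\mathfrak p=o(1)$. So $N\ff_0/\varphi(\ff_0)=1+o(1)$, and the coprimality conditions hold with probability $1-o(1)$.
\end{proof}

We shall read Lemma~\ref{corr} as follows. Weight $z$ by $\prod w(a_i)$ and order the labels of each $z[a_i]$ at random. Then any two labels at each point follow the model law, independently for different points, apart from labels which congruent points are forced to share. When the hypotheses fail we use the \emph{trivial bound}, namely $O(\cL^4)$ times the probability of the divisibility conditions.

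\subsection{The space of local functions}
A \emph{mark} of $z$ is a pair $\sx=(\pi,r)$ consisting of a label and a root $r$ of $Z$ modulo $\pi$. We give it the mass $\mu(\sx)=\mu(\pi)$. A smooth point $a$ has $m$ marks $(\pi,a\bmod\pi)$.

Let $V_z$ be spanned by $U$ and the functions $\log|\varpi_a(a-r)/\varpi|_u$, where $Z(r)=0$ and $u$ is archimedean. These functions tend to the $X_{\sigma,r}$ in mean square, also with the weight $w$. Let $\Psi_z$ be the space of functions on the smooth points of the form
\[
 a\longmapsto\sum_{\sx\text{ a mark of }a}\theta(\sx)+\chi(a),\qquad\chi\in V_z.
\]
We use the inner product $\langle g,g'\rangle=|\cA|^{-1}\sum_aw(a)g(a)g'(a)$. Let $1_\sx$ be the indicator function of the points having the mark $\sx$.

Call a triple $(a,c,\pi)$, with $a\in\cA$, $c\in\cC$ and $\pi$ a label, \emph{discarded} if $(a,c)$ is bad, or $\pi$ is exceptional, or $\pi\mid\Delta(a,c)$. We also call a bad pair $(a,c)$ discarded. A label dividing $\Delta(a,c)$ never occurs when $a$ and $c$ are both smooth, because the two sets of labels are disjoint.

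\begin{lemma}\label{prune}
For each $z$ there are sets $\cA_z,\cC_z$ of smooth points and a set of \emph{regular} marks with the following properties.
\begin{enumerate}[label=(\alph*)]
\item Weight $z$ by $w(a)w'(c)$, for a good pair $(a,c)$. Then $(a,c)\in\cA_z\times\cC_z$ with probability $1-o(1)$, uniformly. This remains true conditionally on the occurrence of a label $\pi$ for which $(a,c,\pi)$ is not discarded.
\item Suppose $\cA_z\neq\emptyset$, and put
\[
 \mathcal S(g)=\sum_{\sx\text{ regular}}\frac{\langle g,1_\sx\rangle^2}{\mu(\sx)}+\sum_\chi\langle g,\chi\rangle^2,
\]
where $\chi$ runs over a basis of $U$ and the other generators of $V_z$. Then $\mathcal S(g)\ll\|g\|^2$ for all functions $g$ on $\cA$. The orthogonal projection $\Pi_z$ of $\RR^{\cA_z}$ onto the restriction of $\Psi_z$ satisfies $\|\Pi_zg\|^2\ll\mathcal S(g)$.
\item If $g$ is supported on the points which are bad for a given $c$, then $\|\Pi_zg\|=o(\|g\|)$.
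\end{enumerate}
The primed versions of (b) and (c) hold as well.
\end{lemma}

\begin{proof}
Let $\kappa(\xi,\xi')$ be the two-dimensional model density at points other than the centers. Put
\[
 D(\sx)=\frac1{\mu(\sx)}\sum_{\alpha\in\Omega}\sum_{\sx'\neq\sx}
 \Bigl|\frac{1}{|\cA_\alpha|}\sum_{a\in\cA_\alpha}\frac{w(a)1_\sx(a)1_{\sx'}(a)}{m(m-1)}
 -\kappa(\xi_\sx,\xi_{\sx'})\mu(\sx)\mu(\sx')\Bigr|.
\]
We claim that, under each of the measures in (a), both $\int D\,d\mu$ and the value of $D$ at any mark of $a$ tend to zero in probability.

Condition on $\sx$ and $\sx'$ being marks, with distinct non-exceptional labels. The first and second moments of the inner sum involve the points $a,c$ and at most two further points $a_1,a_2$, lying in the class that $\sx$ and $\sx'$ define. By Lemma~\ref{sparse}, all but $O(\cL^{-20})$ of these tuples are pairwise good. The condition on labels in Lemma~\ref{corr} fails only for a proportion $O(1/Q)$ of the choices of the $a_i$ and of the residues that are being summed over. Exceptional or repeated labels account for a proportion $\cL^{O(1)}/Q$. All these cases are absorbed by the trivial bound. By Lemma~\ref{corr} the two moments are asymptotic to $\kappa\mu\mu$ and its square. This proves the claim.

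Under the same measures, the image under $\xi$ of the measure on marks tends to Lebesgue measure in probability. Indeed, before weighting, the numbers of roots modulo distinct primes are essentially independent, with mean $1+o(1)$ and bounded variance. The mass of an interval thus has variance $Q^{-c}$ for some $c>0$, and the weighting costs only $\cL^{O(1)}$.

Let $\delta\to0$ slowly. Call a mark regular if its label is not exceptional and $D(\sx)\le\delta$. Put $\cA_z=\emptyset$ unless $\int D\,d\mu\le\delta$, the irregular marks have mass at most $\delta$, and the distribution of $\xi$ is within $\delta$ of Lebesgue measure. If these conditions hold, let $\cA_z$ consist of the smooth points all of whose marks are regular. Then (a) holds.

A regular mark has $\|1_\sx\|^2\ll\mu(\sx)$, and each point has $m$ marks. By Cauchy--Schwarz, $\mathcal S(g)\ll\|g\|^2$.

Since $D(\sx)\le\delta$, a regular mark loses only a proportion $O(\delta)$ of its points when we pass to $\cA_z$. Let $\theta$ be supported on the regular marks. By Schur's test, the squared norm of $\sum\theta(\sx)+\chi$ on $\cA_z$ equals its value in the model, up to $o(\|\theta\|^2+\|\chi\|^2)$. In the model the cluster is independent of the labels.

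The functions $\sum_j1$ and $\sum_j\xi_{\pi_j}$ belong to $V_z$, the second by the product formula. Every element of $\Psi_z$ can therefore be written with $\theta\perp1,\xi$. Then \eqref{gap} gives
\[
 \Bigl\|\sum\theta(\sx)+\chi\Bigr\|^2\gg\|\theta\|^2+\|\chi\|^2,
\]
and the bound for $\Pi_z$ follows by duality.

Finally, (c) follows from (b), Cauchy--Schwarz, Lemma~\ref{sparse} and $w\ll\cL$.
\end{proof}

\subsection{The main estimate}
An \emph{array} $\phi$ consists of real functions $\phi_0(a,c)$, $\phi_1(a,c,\pi)$ and $\phi_2(a,c,\pi')$, where $\pi$ and $\pi'$ are labels for $p$ and $q$. We use the $L^2$ norm for the uniform probability measure on $\cA\times\cC$ and the measure $\mu$ on labels. The array is \emph{normalized} if every $\phi_1(a,c,\cdot)$ and $\phi_2(a,c,\cdot)$ is orthogonal to $1$ and $\xi$ for the model law. On pairs of smooth points put
\[
 N^\phi(a,c)=\phi_0(a,c)+\sum_{\pi\mid z[a]}\phi_1(a,c,\pi)+\sum_{\pi'\mid z[c]}\phi_2(a,c,\pi').
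\]

For random matrices we use the inner product
\[
 \mathbf E\,\frac1{|\cA||\cC|}\sum_{(a,c)\text{ good}}w(a)w'(c)N(a,c)N'(a,c).
\]
A random matrix is \emph{split} if, for every $z$, it agrees on the good pairs of smooth points with an element of $\Psi_z\otimes\RR^\cC+\RR^\cA\otimes\Psi'_z$.

Let $R\phi_1(\cdot,c,\pi)$ be the result of averaging $\phi_1(\cdot,c,\pi)$ over the classes of $\cA$ modulo $\pi$. The operators $P,R$ act on the variable $a$, and $P',R'$ act on $c$.

\begin{proposition}\label{estimate}
Let $\phi$ be a normalized array of norm $O(1)$, whose discarded entries have norm $o(1)$. If $N^\phi$ is within $o(1)$ of a split matrix, then
\[
 \|PP'\phi_0\|+\|(1-R)P'\phi_1\|+\|P(1-R')\phi_2\|=o(1).
\]
\end{proposition}

\begin{proof}
Let $R_0$ be the mean over $\cA$, and $R_\pi$ the average over classes modulo $\pi$. For $\pi\ne\pi'$ the projections $R_\pi-R_0$ and $R_{\pi'}-R_0$ have product $o(1)$. Since $\sum\mu(\pi)^2=o(1)$, we get
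\begin{equation}\label{sieve}
 \Bigl\|\sum_\pi\mu(\pi)(R_\pi-R_0)\Bigr\|=o(1).
\end{equation}
It follows that $RK$, $KR$ and $R_0K$ agree up to $o(1)$ for any integral operator $K$ in $\xi$ with continuous kernel. The centers, where the model law is different, contribute $o(1)$ to these operators.

Let $\psi$ be the array whose only nonzero component is one of the three in the statement. By the preceding remark, $\psi$ is within $o(1)$ of a normalized array. Its discarded entries have norm $o(1)$: it differs from a component of $\phi$ by averages over clusters and residue classes, to which Lemma~\ref{sparse} applies.

Let $N$ be the restriction of $N^\psi$ to the good pairs in $\cA_z\times\cC_z$. By Lemmas~\ref{corr} and~\ref{prune}(a), $\|N-N^\psi\|=o(1)$, and $\langle N,N^\phi\rangle$ equals its model value up to $o(1)$. This value is $\|\psi_0\|^2$ in the first case. In the second case it is
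\[
 \langle G\psi_1,\phi_1\rangle=\langle G\psi_1,\psi_1\rangle+o(1),
\]
and the third case is symmetric. By \eqref{gap}, it suffices to prove that $\langle N,N^\phi\rangle=o(1)$.

We first show that
\begin{equation}\label{orth}
 \|\Pi_zN\|+\|\Pi_z'N\|=o(1).
\end{equation}
Here and below the norms are taken over all of $\cA_z\times\cC_z$. By symmetry and Lemma~\ref{prune}(b), it is enough to bound the mean of $w'(c)\,\mathcal S(N^\psi(\cdot,c))$. In doing so we may sum over all marks with non-exceptional label, and replace $V_z$ by $V$.

Expanding the squares gives a sum over triples $a,a',c$, with at most two specified labels at each point. Consider the terms where Lemma~\ref{corr} does not apply. For each entry of $\psi$ they form a proportion $O(\cL^{-20})$. So they contribute $o(1)$, by the trivial bound and Schur's test.

The other terms have their model values. Let $\bar\psi(a,c)$ be the model expectation of $N^\psi(a,c)$ over the labels of $a$. Let $\widetilde\psi(a,c,\pi)$ be the same expectation given that $\pi$ is one of these labels. In the third case we first reduce, by Cauchy--Schwarz, to a single label $\pi'$ of $c$, and keep it as a parameter. The result is
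\[
 O\bigl(\|(1-P)\bar\psi\|^2+\|R\widetilde\psi\|^2\bigr)+o(1).
\]
In the first and third cases, $\bar\psi=\widetilde\psi$ is independent of $\pi$ and orthogonal to $V$, so both terms are $o(1)$ by \eqref{sieve}. In the second case $\bar\psi=o(1)$ and $\widetilde\psi=\psi_1+K\psi_1$, with $K$ as above and $R\psi_1=0$. Again both terms are $o(1)$. This proves \eqref{orth}.

Now let $Y$ be the split matrix near $N^\phi$, extended by zero on the bad pairs. There is a matrix $Y^\flat$ supported on the bad pairs such that $(1-\Pi_z)(1-\Pi_z')(Y+Y^\flat)=0$ on $\cA_z\times\cC_z$. By Lemma~\ref{prune}(c), $\|Y^\flat\|\le2\|Y\|=O(1)$. Therefore
\[
 |\langle N,Y\rangle|=|\langle N,Y+Y^\flat\rangle|
 \le(\|\Pi_zN\|+\|\Pi'_zN\|)\,\|Y+Y^\flat\|=o(1).\qedhere
\]
\end{proof}

\section{Products with units}\label{sec-units}

By Lemma~\ref{moving} and $K_2(\Qb)=0$, Theorem~\ref{units} reduces to showing that $\{\varepsilon,f,y\}=0$ for an admissible symbol $\{f,y\}$.

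\subsection{Choice of the data}
There are infinitely many $b$ for which all the roots of $q(y)=b$ are units: take $b$ a unit in the cubic case, and $1-b$ a unit in the quadratic case. Choose two general such values $b,b_\infty$.

Change the coordinates $t,x,y$ so that $b_\infty$, and one point above it on each of the two lines, go to infinity. After scaling, our symbol has the form $\{f,h\}$ modulo $\Qb^*\cdot F^*$, where
\[
 f=\frac{x-\alpha_1}{x-\alpha_2},\qquad h=\frac{y-\gamma_1}{y-\gamma_2},
\]
and
\begin{equation}\label{unitvalues}
 h(s)\text{ is a unit whenever }q(s)=b.
\end{equation}

Choose $k$ and $S$ as in \S\ref{data}, with $\varepsilon\in k$ and with $b$ and these four points in $\cO_S$. Enlarge $\{\alpha_1,\alpha_2\}$ and $\{\gamma_1,\gamma_2\}$ to large sets $\Omega,\Omega'$ by adding general points. We do this so that every point has a \emph{twin}, meaning another point so close to it at the places of $S$ that all functions in $U$, or in $U'$, agree on the two. The dimensions of $U$ and $U'$ stay bounded.

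Let $r_i(t)$ and $s_j(t)$ be the roots of $p(x)=t$ and $q(y)=t$. We claim that the algebraic functions
\[
 \alpha-r_i(t)\quad(\alpha\in\Omega),\qquad\gamma-s_j(t)\quad(\gamma\in\Omega')
\]
are multiplicatively independent modulo constants. Except for $\gamma=\gamma_1,\gamma_2$, each has a zero at which all the others are invertible. Looking next over $t=\infty$ reduces us to the conjugates of the original function $y$. For $(y+1)^2$ these have distinct zeros. For $y^3/(y+1)$, each conjugate is finite and nonzero at a point where the other two have simple poles. This proves the claim.

By monodromy, the logarithms of the absolute values of these functions are algebraically independent. So, as the three roots of each $z_\sigma$ vary, the tuples of vectors $(X_{\sigma,r},X'_{\sigma,s})$ form a Zariski dense set.

\subsection{The archimedean places}
Put $\ell_\sigma=\sum_rX_{\sigma,r}$. This is the uniform limit of $\log|Z(a)/H|_\sigma$. For matrices $\phi_0,\phi_\sigma,\phi'_\sigma$ on $\cA\times\cC$ and a shape $\mathbf z$, let
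\[
 T_{\mathbf z}=PP'\Bigl(\phi_0+\sum_\sigma\ell_\sigma(a)\phi_\sigma+\sum_\sigma\ell'_\sigma(c)\phi'_\sigma\Bigr).
\]

\begin{lemma}\label{arch}
There is a finite set of shapes, independent of $Q$, with the following properties. The spaces $V$ intersect in $U$, and the spaces $V'$ intersect in $U'$. The common kernel of the $T_{\mathbf z}$ is given by
\begin{equation}\label{kernel}
 \phi_0\in U\otimes\RR^\cC+\RR^\cA\otimes U',\qquad
 \phi_\sigma\in1\otimes\RR^\cC+\RR^\cA\otimes U',\qquad
 \phi'_\sigma\in U\otimes\RR^\cC+\RR^\cA\otimes1.
\end{equation}
The distance to this kernel is $O(\sum_{\mathbf z}\|T_{\mathbf z}\|)$.
\end{lemma}

\begin{proof}
The matrices \eqref{kernel} are clearly killed. Conversely, suppose that $T_{\mathbf z}=0$ for all shapes. Then
\[
 \sum_{a,c}\nu_a\nu'_c\Bigl(\phi_0+\sum_\sigma\ell_\sigma(a)\phi_\sigma+\sum_\sigma\ell_\sigma'(c)\phi_\sigma'\Bigr)(a,c)=0
\]
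whenever $\nu\perp V$ and $\nu'\perp V'$. By Zariski density, this holds for arbitrary vectors $X_{\sigma,r},X'_{\sigma,s}$ that are independent modulo $U$ and $U'$. As $\Omega$ and $\Omega'$ are large, it extends by continuity to all $\nu\perp U$, $\nu'\perp U'$ and all vectors $X\perp\nu$, $X'\perp\nu'$.

Taking all the vectors to be zero gives the assertion about $\phi_0$. Now let just one of them be nonzero, and put $\eta(a)=\sum_c\phi_\sigma(a,c)\nu'_c$. We find that the cluster sums of $\nu\eta$ are proportional to those of $\nu$. Apply this to
\[
 \nu=[a_1]-[a_1^*]+[a_2]-[a_2^*],
\]
with the four points in different clusters, and $a_i^*$ in the twin of the cluster of $a_i$. It follows that $\eta$ is constant, which is the assertion about $\phi_\sigma$. The case of $\phi'_\sigma$ is symmetric. The assertion about $V$ and $V'$ follows from the one about $\phi_0$.

The clusters all have the same size. Split $\RR^\cA$ into the functions constant on clusters and the functions with zero cluster sums, and do the same for $\RR^\cC$. Each $T_{\mathbf z}$ is then an orthogonal sum of copies of four fixed linear maps between finite-dimensional spaces. So finitely many shapes suffice, and the bound is uniform in $Q$.
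\end{proof}

\subsection{The relation}
Let $\varphi$ be a $\QQ$-linear map $K_3(F)\to\RR$, and put
\[
 [\lambda;a,c]=\varphi\{\lambda,x-a,y-c\}.
\]
Comparing tame symbols on the $x$-line gives
\[
 \{\varpi_a(x-a),Z(x)\}=\{x-a,Z(a)\}+\sum_{Z(r)=0}\{\varpi_a(r-a),x-r\},
\]
and there is a similar formula on the $y$-line. In $F$, the quotient $Z(x)/Z'(y)=p_0(x)^3/q_0(y)^3$ does not depend on $z$. Computing $\{\varpi_a(x-a),Z/Z',\varpi_c(y-c)\}$, we obtain
\begin{equation}\label{relation}
 [Z(a);a,c]-[Z'(c);a,c]+\kappa(a,c)
 =\sum_r[\varpi_a(r-a);r,c]-\sum_s[\varpi_c(s-c);a,s],
\end{equation}
where $\kappa$ is independent of $z$ and of its shape.

By Dirichlet's unit theorem, every real homomorphism on the multiplicative group of a number field has the form $\sum_u\theta_u\log|\cdot|_u$. We apply this to each side of \eqref{relation}.

The right side is split. To see this, we check that $\log|\varpi_a(a-r)|_u$ lies in $\Psi_z$ for every place $u$. This is clear if $u$ is archimedean or lies over $S$. At another place the function equals $\log\max(1,|r|_u)$, unless $u$ lies over a label $\pi$ of $a$ and $r\equiv a$. In that case $z[a]$ has valuation one at $\pi$. So the roots congruent to $a$ are conjugate over $k_\pi$, and $|a-r|_u$ depends only on the mark.

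On the left side, write $[\lambda;a,c]=\sum_v\phi_v(a,c)\log|\lambda|_v$ for $\lambda\in k^*$. At smooth points, the terms coming from $S$, $\varpi$ and $H$ do not depend on $z$. So the left side has the form
\begin{equation}\label{extended}
 N^\phi(a,c)+\sum_\sigma\phi_\sigma(a,c)\log|Z(a)/H|_\sigma+\sum_\sigma\phi'_\sigma(a,c)\log|Z'(c)/H|_\sigma,
\end{equation}
with $\phi'_\sigma=-\phi_\sigma$.

\subsection{Proof of Theorem~\ref{units}}
Consider all extended arrays $(\phi_0,\phi_1,\phi_2,\phi_\sigma,\phi'_\sigma)$, with no relation imposed between the components. Let $\Phi$ be the space of those for which \eqref{extended} is split for every shape in Lemma~\ref{arch}. It contains the span $\Phi_0$ of the following arrays and their primed analogues.
\begin{enumerate}
\item Arrays supported on discarded entries.
\item Arrays with only $\phi_1$ nonzero, where either $R\phi_1=\phi_1$, or $\phi_1(a,\cdot,\pi)\in U'$ for all $a,\pi$.
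\item For each pair $(a,c)$, the two arrays which express the identities $\sum_j1=m$ and
\[
 \sum_j\xi_{\pi_j}=\Sigma_{a,Q}+\cL^{-1}\sum_\sigma\log|Z(a)/H|_\sigma.
\]
Here $\Sigma_{a,Q}$ is bounded and independent of $z$. For these arrays \eqref{extended} vanishes, and $\phi_\sigma$ does not depend on $\sigma$.
\item The arrays \eqref{kernel}, with one correction. When $\phi_\sigma=1\otimes\chi$, we subtract $3n\log|\varpi|_\sigma\,\chi(c)$ from $\phi_0(a,c)$ at the centers $a$. This correction has norm $o(\|\chi\|)$.
\end{enumerate}

We claim that $\Phi=\Phi_0$ for large $Q$. Otherwise, for arbitrarily large $Q$, choose $\phi\in\Phi$ of norm one and orthogonal to $\Phi_0$. Its discarded entries vanish. Use (3) to normalize it. The result has norm $O(1)$, its discarded entries have norm $o(1)$, and its distance to $\Phi_0$ is still one.

For each shape, apply Proposition~\ref{estimate}, with $\phi_0$ replaced by $\phi_0+\sum\ell_\sigma\phi_\sigma+\sum\ell'_\sigma\phi'_\sigma$. We get
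\[
 \|T_{\mathbf z}\|+\|(1-R)P'\phi_1\|+\|P(1-R')\phi_2\|=o(1).
\]
By Lemma~\ref{arch}, the array is then within $o(1)$ of a sum of arrays of types (2) and (4). This contradiction proves the claim.

In particular, the array defined by $\varphi$ lies in $\Phi_0$. Now
\[
 \varphi\{\varepsilon,f,h\}=\sum_\sigma\log|\varepsilon|_\sigma\sum_{i,j=1}^2(-1)^{i+j}\phi_\sigma(\alpha_i,\gamma_j).
\]
The right side vanishes on arrays of type (1), because the pairs $(\alpha_i,\gamma_j)$ are good. It vanishes trivially on type (2), and on type (3) by the product formula. It vanishes on type (4) because $[\gamma_1]-[\gamma_2]$ is orthogonal to $U'$, by \eqref{unitvalues}. Since $\varphi$ was arbitrary, $\{\varepsilon,f,h\}=0$. \qed

\section{Patching at a finite place}\label{sec-finite}

\subsection{A reduction}
Let $g,h\in F^*$, and choose four general points $a_{ij}$ of the line, $i,j\in\{1,2\}$. By interpolation we can write $g=g_1g_2$ and $h=h_1h_2$, with $g_i=h_j=1$ on the fiber over $a_{ij}$. So it suffices to prove Theorem~\ref{finite} for elements of the following space $\Lambda$.

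We take a coordinate such that $x=0$ is not a branch point. Then $\Lambda$ is spanned by the symbols of functions that are invertible and constant on $x^{-1}(0)$.

Let $\beta\in\Lambda$. A number field $k$ is \emph{adapted} to $\beta$ if $\beta$ is a combination of such symbols over $k$, and if $x^{-1}(0)$ and all the fibers meeting the divisors of their entries consist of $k$-rational points. In a larger field, $\pi$ factors, up to units and powers, into elements of the same kind. So we may always enlarge the field.

Fix an adapted $k$, a finite place $v$, and an integer $\pi\in k$ divisible only by $v$. Let $A\subset k(x)$ be the intersection of the Gauss valuation rings at all finite places other than $v$. It is the localization of $\cO_k[1/\pi][x]$ at the polynomials of unit content, and it is a principal ideal domain. Let $B$ be its integral closure in $k(C)$.

Rescaling $x$ moves the Gauss points at finitely many places to the boundaries of small discs around $0$. After doing so, $B$ is \'etale over $A$, and every entry of $\beta$ is, up to a power, the product of an element of $B^*$ and a constant $v$-unit. These constants affect neither $\pi\cdot\beta$ nor the local symbols defined next. We may therefore assume that $\beta\in\{B^*,B^*\}$.

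\subsection{Local symbols}
Let $X$ be the Berkovich line over $k_v$, and $C^{\rm an}\to X$ the analytic covering \cite{Berkovich}. Write $g\approx1$ at $\xi\in C^{\rm an}$ if $|g(\xi)-1|<1$; this is an open condition on $\xi$. Put
\[
 \cG_\xi=\bigl(k(C)^*/\{g:\ g\approx1\text{ at }\xi\}\bigr)\otimes\QQ.
\]
Let $\cH_\xi$ be the quotient of $\bigwedge^2\cG_\xi$ by the Steinberg relations. These groups are the stalks of sheaves $\cG$ and $\cH$. An element $\beta$ of $K_2(k(C))$ defines a section $\gr\beta$ of $\cH$.

We claim that
\begin{equation}\label{stalk}
 \cG_\xi/\pi^\QQ\longrightarrow\cH_\xi,\qquad g\longmapsto\pi\wedge g,
\end{equation}
is an isomorphism. If $\xi$ has type~3 or lies over a closed point of $C$, then $\cG_\xi$ has dimension two, and the Steinberg elements vanish. Otherwise $\cG_\xi=\pi^\QQ\oplus(\widetilde F^*\otimes\QQ)$, where the residue field $\widetilde F$ has transcendence degree at most one over a finite field. The Steinberg elements then span $\bigwedge^2(\widetilde F^*\otimes\QQ)$, because $K_2(\widetilde F)=0$. This proves the claim.

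We shall use the following form of approximation. Let $\Theta$ be a polynomial function on $B^r$, with coefficients in $A$ generating the unit ideal, and let $\zeta\in X$. Then the points where $\Theta$ is a unit of $A$ are dense in $k(C)^r$, for the valuations over $\zeta$ and over $0$. Over closed points we may use the discrete valuations, and so prescribe jets exactly.

To see this, suppose $\zeta\ne\infty$; the other case follows by a change of coordinate. In a basis of $B$, add to a given point of $B^r$ the vector
\[
 \pi^e\omega\,(x^{N_1},x^{N_2},\dots).
\]
Here $\omega$ is a polynomial of unit content vanishing to high order at the closed points concerned. For rapidly increasing $N_i$, the monomials in the Taylor expansion of $\Theta$ contribute in disjoint ranges of degrees. So the value of $\Theta$ has unit content for every $e$, and for large $e$ the change is small at $\zeta$. The same device, applied to denominators, shows that $B$ is itself dense.

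\begin{lemma}\label{local}
Let $\beta\in\{B^*,B^*\}$, and suppose that $\gr\beta$ vanishes over $\zeta\in X$. If $\zeta$ lies over a closed point, suppose that the fiber of this point is $k$-rational, or that the entries of $\beta$ are invertible on it. Then $\beta$ is a combination of symbols $\{f,g\}$ with $f\in A^*$ and $f\approx1$ at $\zeta$.
\end{lemma}

\begin{proof}
Let $J\subset B^*$ consist of the functions that are $\approx1$ at all points $\xi$ over $\zeta$. In the last case of the hypothesis we use only functions that are invertible on the fiber, and the corresponding subgroups of the $\cG_\xi$. By approximation, $(B^*/J)\otimes\QQ=\prod\cG_\xi$.

\emph{Step 1: $\beta\in\{J,B^*\}$.} By approximation, every Steinberg relation in $\bigwedge^2\prod\cG_\xi$ comes from some $g$ with $g,1-g\in B^*$. Take $g$ arbitrary at one point $\xi$, and $1-g$ small but otherwise arbitrary at the other points. Comparing two such choices kills the terms $\cG_\xi\wedge\cG_{\xi'}$ with $\xi'\ne\xi$. The same relations then give the Steinberg relations at $\xi$. So $\{B^*,B^*\}/\{J,B^*\}$ injects into $\bigoplus\cH_\xi$.

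\emph{Step 2: $\{J,B^*\}=\{J,J\}$.} Let $g\in J$. Raising $g$ to powers of the residue characteristic makes it as close to $1$ over $\zeta$ as we like.

The group $B^*$ is generated by functions $h$ with $|h|<1$ over $\zeta$ and with at most one zero there, a simple one. If $h$ has such a zero, we first divide $g$ by an element of $A^*\cap J$ having the same value at it. This changes $\{g,h\}$ by a symbol of the required form, so we may ignore the change. We may therefore assume that $(1-g)/h$ is regular and small over $\zeta$.

For $r'\in J$ put $r=r'g+(1-g)/h$, so that $g=(1-hr)/(1-hr')$. By approximation we can choose $r'$ so that $r$, $1-hr$ and $1-hr'$ all lie in $J$. Then $\{1-hr,h\}=-\{1-hr,r\}\in\{J,J\}$, and likewise for $r'$.

\emph{Step 3.} Let $g,h\in J$, taken very close to $1$ over $\zeta$. Let $\theta$ generate $k(C)$ over $k(x)$; when $\zeta$ lies over a closed point, we also ask that it generate the fiber algebra. Let $\theta'$ be a general M\"obius transform of $\theta$ whose coefficients are constant $v$-units; in the quadratic case we use an affine transform.

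Choose $g_0,h_0\in B^*$ close to $\theta,\theta'$. We can do this so that the determinants of \S\ref{reduction} lie in $A^*$ for each of the four pairs $(g_0g^i,h_0h^j)$, $i,j\in\{0,1\}$. By continuity, the ratios of the determinants of each pair are close at $\zeta$ to constant $v$-units. So a power of each ratio is $\approx1$. Since $\{g,h\}$ is the alternating sum of the four symbols, \eqref{cubic} completes the proof.
\end{proof}

\subsection{Partitions of a constant}
Every open cover of $X$ has a finite refinement $(V_i)$ for which there are $l_i\in k(x)^*$ with
\[
 \prod_il_i=\pi,\qquad l_i\approx1\text{ outside a compact subset of }V_i.
\]
Indeed, cut the tree $X$ at finitely many points of type~3, into pieces whose closures lie in members of the cover. Each piece is a disc $D$, or all of $X$, with finitely many smaller discs $D'$ removed. Here a disc is a set $\{|P|<r\}$, with $P\in k[x]$ irreducible over $k_v$.

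For suitable large $i,j$, the function
\[
 s_D=\frac{\pi+P^i/\pi^j}{1+P^i/\pi^j}
\]
is $\approx\pi$ inside $D$ and $\approx1$ outside, except on an arbitrarily thin annulus around the boundary point. Take $l_i=s_D/\prod s_{D'}$, with $s_X=\pi$. We may arrange that $0$ lies in only one $V_i$, and that the divisors avoid $0$ and $\infty$. Note that $l_i(\infty)\in\{1,\pi\}$.

\begin{lemma}\label{patch}
Let $k$ be adapted to $\beta\in\Lambda$. Suppose that over a neighborhood of each $\zeta\in X$ we are given a section $\kappa_\zeta$ of $\cG$ with $\gr\beta=\pi\wedge\kappa_\zeta$, and that $\kappa_0=1$. Then there are $V_i,l_i$ as above, and $g_i\in k(C)^*\otimes\QQ$ representing some $\kappa_{\zeta_i}$ over $V_i$, such that $\sigma=\sum_i\{l_i,g_i\}$ lies in $\Lambda$ and
\[
 \pi\cdot(\beta+\sigma)=0.
\]
\end{lemma}

\begin{proof}
By approximation, represent $\kappa_\zeta$ over $\zeta$ by an element $g_\zeta\in B^*\otimes\QQ$ which equals $1$ on $x^{-1}(0)$. Over a closed point with non-rational fiber, $\gr\beta=0$, so there $g_\zeta$ can be taken invertible.

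Apply Lemma~\ref{local} to $\beta-\{\pi,g_\zeta\}$, and use the compactness of $X$. We obtain $V_i,l_i,g_i$ and identities
\[
 \beta=\{\pi,g_i\}+\sum_j\{f_{ij},g_{ij}\},\qquad f_{ij}\in A^*,\quad f_{ij}\approx1\text{ on }V_i.
\]

We now move the divisors of the $l_i$, using Moret-Bailly's theorem on incomplete Skolem data \cite[Th\'eor\`eme~1.3]{MB}. We need the following case of it. Let $Z\subset\PP^1$ be a closed subscheme which is finite over $\cO_k[1/\pi]$, and let $e\in\Qb$. Then there is $e'\in\Qb$ whose closure misses $Z$, and whose conjugates over $k(e)$ are all arbitrarily close to $e$ at every place over $v$.

Take for $Z$ the closure of $\infty$ and of the divisors of the $f_{ij}$. In all the $l_i$, replace each monic irreducible factor, with root $e$, by the rational power of the minimal polynomial of $e'$ that has the same degree. The resulting functions $l_i'$ still have product $\pi$, and are still $\approx1$ outside a compact subset of $V_i$. We rename them $l_i$, allowing from now on rational exponents.

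Every tame symbol of $\{l_i,f_{ij}\}$ is now an algebraic unit. At $v$, each of the two functions is $\approx1$ on the divisor of the other. At any other finite place, both have Gauss norm one and their divisors have disjoint reductions. So $\{l_i,f_{ij},g_{ij}\}=0$, by Theorem~\ref{units}. Hence
\[
 \pi\cdot\beta=\sum_il_i\cdot\beta=\sum_i\{l_i,\pi,g_i\}=-\pi\cdot\sigma.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{finite}}
We first compute $\gr\sigma$. By \eqref{stalk}, we have $g_j=g_i\pi^{c_{ji}}$ in $\cG$ over $V_i\cap V_j$, where $(c_{ji})$ is a cocycle of locally constant rational functions on $C^{\rm an}$. Over $V_i$ this gives
\begin{equation}\label{grsigma}
 \gr\sigma=\pi\wedge g_i-\pi\wedge g_i',\qquad g_i'=\prod_jl_j^{c_{ji}}.
\end{equation}
Each factor of $g_i'$ is extended by $1$ outside $V_j$. Since $\prod l_j=\pi$, we have $g'_i/g'_e=\pi^{c_{ei}}=g_e/g_i$. So the products $g_ig_i'$ glue to a global section of $\cG$, and this section is trivial over $0$.

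We apply Lemma~\ref{patch} three times. The hypotheses of the first two cases are preserved by finite extension of $k$, so each time we may assume that $k$ is adapted.

\emph{Case 1: $\gr\beta=0$.} Take $\kappa_\zeta=1$ and $g_i=1$. Then $\sigma=0$, so $\pi\cdot\beta=0$.

\emph{Case 2: $\gr\beta=\pi\wedge\kappa$ for a global section $\kappa$ which is trivial over $0$.} Take $\kappa_\zeta=\kappa$. Then $c_{ji}=0$, so $\gr(\beta-\sigma)=0$. By Case~1,
\[
 0=\pi\cdot(\beta-\sigma)=2\,\pi\cdot\beta.
\]

\emph{Case 3: $\beta\in\Lambda$ is arbitrary.} The sections $\kappa_\zeta$ exist by \eqref{stalk}, and we can take $\kappa_0=1$. By \eqref{grsigma}, $\gr(2\beta-\sigma)=\pi\wedge g_ig_i'$. So Case~2 applies to $2\beta-\sigma$, and
\[
 0=\pi\cdot(2\beta-\sigma)=3\,\pi\cdot\beta.
\]
This proves Theorem~\ref{finite}. \qed

\section{Correspondences and the main theorem}\label{end}

\subsection{Proof of Theorem~\ref{main}}
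The case of a map of degree one is Milnor's theorem. Class groups are finite, so $\Qb^*\otimes\QQ$ is spanned by the units and the elements $\pi$ of Theorem~\ref{finite}. Theorems~\ref{units} and~\ref{finite}, together with \eqref{constants}, give $K_3(F)=0$. Hence $K_n(F)=0$ for all $n\ge3$, and $K_n(k(C))$ injects into this group.

A curve of genus $g$ over $\Qb$ has gonality at most $\lfloor(g+3)/2\rfloor$. This gives the last assertion. \qed

\subsection{Proof of Corollary~\ref{cor}}
Work over $\Qb$, and let $n\ge3$. The Gersten resolution reads
\[
 0\to\mathrm H^0(C,\cK^M_n)_\QQ\to K_n(\Qb(C))\to\bigoplus_PK_{n-1}(\Qb)\to\mathrm H^1(C,\cK_n^M)_\QQ\to0,
\]
and its third term vanishes. So $\mathrm H^1$ is torsion and $\mathrm H^0(C,\cK^M_n)_\QQ=K_n(\Qb(C))$.

Chow correspondences act on $K$-cohomology \cite{Rost}. The degenerate ones act on this group through the $K$-cohomology of a point, hence by zero. Correspondences between curves, modulo the degenerate ones, are the homomorphisms of their Jacobians; see \cite[\S7]{AR}. So $C\mapsto K_n(\Qb(C))$ extends to an additive functor on abelian varieties up to isogeny.

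By Theorem~\ref{main}, this functor kills every factor of a trigonal or hyperelliptic Jacobian. An abelian variety of dimension at most three is isogenous to a product of Jacobians of curves of genus at most three \cite{OU}, so it is killed as well. The assertions over $k$ follow by transfer. \qed

\begin{thebibliography}{99}
\bibitem{AR} E.~Aldrovandi and N.~Ramachandran, \emph{Fiber integration of gerbes and Deligne line bundles}, arXiv preprint, 2021.
\bibitem{BT} H.~Bass and J.~Tate, \emph{The Milnor ring of a global field}, Algebraic $K$-theory II, Lecture Notes in Math. 342, Springer, 1973, 349--446.
\bibitem{Becher} K.~J.~Becher, \emph{Milnor $K$-groups and finite field extensions}, $K$-Theory 27 (2002), 245--252.
\bibitem{BG} K.~Belabas and H.~Gangl, \emph{Generators and relations for $K_2\cO_F$}, $K$-Theory 31 (2004), 195--231.
\bibitem{Berkovich} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.
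\bibitem{Elliott} P.~D.~T.~A.~Elliott, \emph{Arithmetic functions and integer products}, Springer, 1985.
\bibitem{Garland} H.~Garland, \emph{A finiteness theorem for $K_2$ of a number field}, Ann. of Math. 94 (1971), 534--548.
\bibitem{Geisser} T.~Geisser, \emph{Tate's conjecture, algebraic cycles and rational $K$-theory in characteristic $p$}, $K$-Theory 13 (1998), 109--122.
\bibitem{Kahn} B.~Kahn, \emph{\'Equivalences rationnelle et num\'erique sur certaines vari\'et\'es de type ab\'elien sur un corps fini}, Ann. Sci. \'Ecole Norm. Sup. 36 (2003), 977--1002.
\bibitem{Kai} W.~Kai, \emph{Notes on Mitsui's Prime Number Theorem with Siegel zeros}, arXiv:2209.11816.
\bibitem{Landreau} B.~Landreau, \emph{A new proof of a theorem of van der Corput}, Bull. London Math. Soc. 21 (1989), 366--368.
\bibitem{Milnor} J.~Milnor, \emph{Algebraic $K$-theory and quadratic forms}, Invent. Math. 9 (1970), 318--344.
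\bibitem{MB} L.~Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem II}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989), 181--194.
\bibitem{OU} F.~Oort and K.~Ueno, \emph{Principally polarized abelian varieties of dimension two or three are Jacobian varieties}, J. Fac. Sci. Univ. Tokyo 20 (1973), 377--381.
\bibitem{Rost} M.~Rost, \emph{Chow groups with coefficients}, Doc. Math. 1 (1996), 319--393.
\bibitem{Soule} C.~Soul\'e, \emph{Groupes de Chow et $K$-th\'eorie de vari\'et\'es sur un corps fini}, Math. Ann. 268 (1984), 317--345.
\end{thebibliography}

\end{document}
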